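\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{algo}{Algorithm}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\setlist[enumerate]{label=$\rm{(\roman*)}$}

\newcommand{\sR}{\mathbb{R}}
\newcommand{\sE}{\mathbb{E}}
\newcommand{\bO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gap}{\mathtt{Gap}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\inn}[2]{\left\langle #1 , #2 \right\rangle}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Fast OGDA on the cube: dimension-free rates for smooth\\ convex-concave minimax problems in the $\ell_\infty$ geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

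\begin{document}
\maketitle

\begin{abstract}
We study convex-concave minimax problems in which both variables range over convex subsets of cubes, and the gradient of the objective function is $L$-Lipschitz continuous from $\ell_\infty$ to $\ell_1$. In this geometry smooth convex minimization has a complexity that does not depend on the dimension. For minimax problems with a general nonlinear coupling, all bounds known to us are at least linear in the dimension. We show that this dependence can be removed.

We start from a dynamical system with vanishing damping and discretize it first implicitly and then explicitly. The explicit algorithm combines Nesterov momentum with the operator correction term of the Optimistic Gradient Descent Ascent (OGDA) method. It is deterministic, and its last iterate has a duality gap of at most $\varepsilon$ after
$\bO\big( (L/\varepsilon)^4 \min\{1+\sqrt{\log m},\, L/\varepsilon\} \big)$
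gradient evaluations, where $m$ is the dimension of the maximization variable. In particular, $\bO((L/\varepsilon)^5)$ evaluations suffice in every dimension. For bilinear problems the bound improves to $\bO((1+\sqrt{\log m})L/\varepsilon)$. The main tool is a nonlinear form of Grothendieck's inequality, which controls the correction term along near best responses.
\end{abstract}

\noindent \textbf{Key Words.} minimax problem, $\ell_\infty$ geometry, oracle complexity, Optimistic Gradient Descent Ascent (OGDA) method, Nesterov momentum, Lyapunov analysis, Grothendieck's inequality
\vspace{1ex}

\noindent \textbf{AMS subject classification.} 46B85, 49M29, 65K15, 68Q25, 90C25, 90C47

\section{Introduction}

Let $X \subseteq [-1,1]^n$ and $Y \subseteq [-1,1]^m$ be nonempty, closed and convex sets, the main example being the cubes themselves. Let $\Phi \colon \sR^n \times \sR^m \to \sR$ be continuously differentiable, convex in its first argument and concave in its second. We consider the problem
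\begin{equation}\label{pb}
\min_{x \in X} \max_{y \in Y} \Phi(x,y),
\end{equation}
and we measure the quality of a pair $(x,y) \in X \times Y$ by the \emph{duality gap}
\[
\Gap(x,y) := \varphi(x) - \min_{u \in X} \Phi(u,y), \qquad \text{where} \quad \varphi(x) := \max_{v \in Y} \Phi(x,v).
\]
Smoothness is measured in the norm that belongs to the cube. Throughout the paper we assume that there are constants $L_x, L_y \geq 0$ and $L_{xy} > 0$ such that, for all $x,x' \in \sR^n$ and $y,y' \in \sR^m$,
\begin{equation}\label{lip}
\begin{aligned}
\norm{\nabla_x \Phi(x,y) - \nabla_x \Phi(x',y)}_1 & \leq L_x \norm{x-x'}_\infty, \\
\norm{\nabla_x \Phi(x,y) - \nabla_x \Phi(x,y')}_1 & \leq L_{xy} \norm{y-y'}_\infty, \\
\norm{\nabla_y \Phi(x,y) - \nabla_y \Phi(x,y')}_1 & \leq L_y \norm{y-y'}_\infty .
\end{aligned}
\end{equation}
If the monotone operator $V := (\nabla_x \Phi, -\nabla_y \Phi)$ is $L$-Lipschitz continuous from $\ell_\infty$ to $\ell_1$, then all three constants can be taken equal to $L$. Arbitrary boxes are reduced to this setting by translating and rescaling the coordinates.

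The cube is the standard example of a domain on which proximal methods lose their independence of the dimension. A function that is $1$-strongly convex with respect to $\norm{\cdot}_\infty$ on $[-1,1]^n$ has a range of order at least $n$ (see \cite{SidfordTian}). This obstruction is known as the $\ell_\infty$ barrier. It has been overcome for smooth convex minimization, by the conditional gradient method, and for certain bilinear games, by area convexity. To our knowledge, the following question has remained open.

\begin{quote}
\emph{Can \eqref{pb} be solved to accuracy $\varepsilon$ with a number of gradient evaluations that is polynomial in $L/\varepsilon$ and independent of the dimensions, or at least polylogarithmic in them?}
\end{quote}

In this paper we give a positive answer to the stronger, dimension-independent form of the question.

\subsection{Related works}

We review what the available methods give for \eqref{pb} when $V$ is $L$-Lipschitz continuous from $\ell_\infty$ to $\ell_1$.

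The Mirror Prox method of Nemirovski \cite{Nemirovski} reaches accuracy $\varepsilon$ in $\bO(L\Omega/\varepsilon)$ iterations, where $\Omega$ is the range of a $1$-strongly convex distance generating function. On the product of two cubes, the best possible choice leads to
\[
\bO\left( \frac{(n+m)L}{\varepsilon} \right)
\]
iterations. Cutting plane methods \cite{NOR} depend logarithmically on $1/\varepsilon$, but again at least linearly on the dimension. Uniformly convex regularizers give dimension-free bounds in $\ell_p$ for finite $p>2$, with exponents that grow with $p$. For instance, Diakonikolas-Daskalakis-Jordan \cite{DDJ} make the dual norm of $V$ smaller than $\varepsilon$ in $\bO(\varepsilon^{-p})$ steps. Such bounds give nothing for $p = \infty$.

If $\Phi$ does not depend on $y$, the conditional gradient method \cite{FrankWolfe} needs $\bO(L/\varepsilon)$ gradients. Guzm\'an-Nemirovski \cite[Corollary 1]{GN} proved that, in the worst case, every deterministic method has an error of
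\begin{equation}\label{GNbound}
\Omega\left( \frac{L}{k \log n} \right)
\end{equation}
after $k \leq n$ steps on the cube. The conditional gradient method cannot be applied to $\varphi$, which is in general nonsmooth. Nor can $\varphi$ be treated as an arbitrary Lipschitz continuous convex function, since minimizing such functions over the cube to a small constant accuracy requires a number of queries of order $n$ (see \cite{NY}). Smoothing \cite{Nesterov05} helps when one of the two sets carries a strongly convex function of moderate range, which is not the case for two cubes. The conditional gradient rates for saddle point problems of Gidel-Jebara-Lacoste-Julien \cite{Gidel} require strong convexity of the function or of the sets.

Sherman \cite{Sherman} broke the $\ell_\infty$ barrier for bilinear games between a cube and a simplex, obtaining the rate $\bO(1/k)$ up to logarithmic factors. His technique of area convexity was developed further in \cite{Boob,CST,JT}. It builds a regularizer from the absolute values of the entries of the game matrix, so it relies on a bilinear coupling that is explicitly given. The recent progress on non-Euclidean oracle complexity in \cite{BGMM,Loginov} concerns feasible sets, such as the $\ell_1$ ball, that are smaller than the unit ball of the norm in which regularity is measured.

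In Hilbert spaces, Bo\c{t}-Csetnek-Nguyen \cite{BCN} introduced the Fast OGDA dynamics, which for a constant time scaling reads
\[
\ddot z(t) + \frac{\alpha}{t} \dot z(t) + \frac{d}{dt} V(z(t)) + \frac{\alpha}{2t} V(z(t)) = 0 .
\]
Its discretizations combine Nesterov momentum with the correction term $V(z^k) - V(z^{k-1})$ of the OGDA method \cite{Popov}, and for $\alpha > 2$ they achieve $\norm{V(z^k)} = o(1/k)$. The same paper interprets the trajectory as a running average of an auxiliary one. The constants in these results involve Euclidean distances, which on the cube grow with the dimension.

\subsection{Our contributions}

Following \cite{BCN}, we use an operator correction term. As in that paper, it appears together with a momentum that has an averaging interpretation. We let the two ingredients act on different time scales. The momentum drives an outer iteration, and the correction term drives an inner loop with coordinatewise step sizes. We write
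\[
\omega := 1 + \sqrt{\log m}.
\]

\begin{mdframed}
{\bf Main result.} {\it Let $L_x, L_{xy}, L_y \leq L$ and $0 < \varepsilon \leq L$. The explicit Fast OGDA method on the cube (Algorithm \ref{algo:ex}) produces a pair $(x,y) \in X \times Y$ with $\Gap(x,y) \leq \varepsilon$ after
\[
\bO\left( \left(\frac{L}{\varepsilon}\right)^4 \min\left\{ \omega, \frac{L}{\varepsilon} \right\} \right)
\]
evaluations of partial gradients of $\Phi$. The implied constant is absolute.}
\end{mdframed}

Theorem \ref{thm:main} gives the dependence on each of the three constants in \eqref{lip}. In particular, for $\Phi(x,y) = \inn{x}{Ay} + \inn{b}{x} + \inn{c}{y}$ the method needs $\bO(1 + \omega \norm{A}_{\infty \to 1}/\varepsilon)$ matrix-vector products and no access to the entries of $A$.

The proof rests on the following mechanism. The error of an optimistic method with coordinatewise step sizes is governed by the $\ell_1$ norm of the vector
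\[
\Big( \sum\nolimits_j (g^j - g^{j-1})^2 \Big)^{1/2},
\]
where the $g^j$ are the observed gradients and all operations are componentwise. If the gradient is a linear function of $y$, Grothendieck's inequality bounds this quantity independently of the dimension. For a general Lipschitz map no comparable bound holds, because every step may change a new coordinate of the gradient. We show that for a convex-concave function the map $\nabla_x \Phi(x,\cdot)$ is almost affine on near best responses to $x$, and that this is enough for an inequality of Grothendieck type with an error term (Theorem \ref{thm:corr}). The momentum confines each inner loop to a region of size $\bO(1/k)$. This makes the responses so nearly optimal that the error term can be absorbed.

\begin{rmk}{\bf (borrowed tools)}
The outer scheme is a minimax version of the contracting-point methods in \cite{DN}, and nested schemes for minimax problems appear, for instance, in \cite{LJJ}. The update of the minimization variable is an optimistic version \cite{RS,MY} of the adaptive method of \cite{DHS,MS}. Step sizes driven by the movement of the iterates come from \cite{BL,ENV}. The proximal steps are computed by conditional gradient iterations, as in \cite{LanZhou,Nesterov18}. The Gaussian argument in Lemma \ref{lem:groth} is due to Maurey and Pisier \cite{Pisier}. What is new is Theorem \ref{thm:corr} and its use in closing the Lyapunov analysis.
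\end{rmk}

\noindent{\bf Notation.} Squares, square roots and products of vectors are taken componentwise. For a vector $d$ with nonnegative entries we set $\norm{y}_d^2 := \sum_l d_l y_l^2$. We will often use that $X$ and $Y$ have $\ell_\infty$ diameter at most $2$.

\section{The continuous time approach}

This short section explains the choice of the momentum. It is not used in the later proofs.

\begin{mdframed}
For $t_0 > 0$ we consider on $[t_0,+\infty)$ the system
\begin{equation}\label{ds}
\begin{cases}
\dot x(t) = \dfrac{2}{t}\big(u(t) - x(t)\big), \qquad \dot y(t) = \dfrac{2}{t}\big(v(t) - y(t)\big), \\[2ex]
v(t) \in \argmax\limits_{v \in Y} \Phi(x(t),v), \qquad u(t) \in \argmin\limits_{u \in X} \inn{\nabla_x \Phi(x(t),v(t))}{u} .
\end{cases}
\end{equation}
\end{mdframed}

The trajectory $x$ is a running average of $u$. Wherever $u$ is differentiable, we have $\ddot x + \frac{3}{t} \dot x = \frac{2}{t} \dot u$, which displays the vanishing damping. The system is related to the best response dynamics studied in \cite{HS}.

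\begin{thm}
Let $(x,y) \colon [t_0,+\infty) \to X \times Y$ be locally absolutely continuous and satisfy \eqref{ds} almost everywhere. Then
\[
\Gap(x(t),y(t)) \leq \frac{t_0^2}{t^2} \, \Gap(x(t_0),y(t_0)) \quad \forall t \geq t_0 .
\]
\end{thm}

\begin{proof}
Fix $w \in X$ and consider the locally absolutely continuous energy function
\[
\E_w(t) := t^2 \big( \varphi(x(t)) - \Phi(w,y(t)) \big).
\]
The function $s \mapsto \varphi(x(s)) - \Phi(x(s),v(t))$ is nonnegative and vanishes at $s=t$. Hence, for almost every $t$,
\[
\frac{d}{dt} \varphi(x) = \inn{\nabla_x \Phi(x,v)}{\dot x} \leq \frac{2}{t} \inn{\nabla_x \Phi(x,v)}{w - x} \leq \frac{2}{t} \big( \Phi(w,v) - \varphi(x) \big).
\]
By concavity, $\frac{d}{dt} \Phi(w,y) \geq \frac{2}{t} \big( \Phi(w,v) - \Phi(w,y) \big)$. The two estimates give $\dot \E_w \leq 0$ almost everywhere, and we conclude by maximizing over $w$.
\end{proof}

In \eqref{ds}, $v(t)$ is a best response at the current point, and $u(t)$ is optimal against $v(t)$. In discrete time we impose these two requirements at the new point.

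\section{An implicit algorithm}

For $\hat x \in X$ and $0 < \gamma \leq 1$ we define the convex-concave function
\begin{equation}\label{H}
H_{\hat x,\gamma}(u,v) := \frac{1}{\gamma} \Phi\big( (1-\gamma)\hat x + \gamma u, v \big).
\end{equation}
We call $(\bar u,\bar v) \in X \times Y$ a \emph{$\rho$-saddle point} of $H_{\hat x,\gamma}$ if
\[
H_{\hat x,\gamma}(\bar u,v) - H_{\hat x,\gamma}(u,\bar v) \leq \rho \quad \forall (u,v) \in X \times Y.
\]
From now on $\gamma_k := \frac{2}{k+2}$ for every $k \geq 0$.

\begin{mdframed}
\begin{algo}\label{algo:im}{\bf (Implicit scheme)}
Let $(x^0,y^0) \in X \times Y$. For every $k \geq 0$ choose a $\rho_k$-saddle point $(\bar u^k,\bar v^k)$ of $H_{x^k,\gamma_k}$ and set
\[
x^{k+1} := (1-\gamma_k) x^k + \gamma_k \bar u^k, \qquad y^{k+1} := (1-\gamma_k) y^k + \gamma_k \bar v^k .
\]
\end{algo}
\end{mdframed}

The Nesterov momentum becomes visible when the first update is written, for $k \geq 1$, as
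\[
x^{k+1} = x^k + \left( 1 - \frac{3}{k+2} \right)(x^k - x^{k-1}) + \frac{2}{k+2} (\bar u^k - \bar u^{k-1}).
\]

\begin{thm}\label{thm:im}
Let $(x^k,y^k)_{k \geq 0}$ be generated by Algorithm \ref{algo:im}, and assume that $\rho_k \leq c \gamma_k$ for some $c \geq 0$ and every $k \geq 0$. Then
\[
\Gap(x^k,y^k) \leq \frac{4c}{k+1} \quad \forall k \geq 1 .
\]
\end{thm}

\begin{proof}
Let $(u,v) \in X \times Y$. The choice of $(\bar u^k,\bar v^k)$ and the convexity of $\Phi(\cdot,\bar v^k)$ give
\[
\Phi(x^{k+1},v) \leq \Phi\big( (1-\gamma_k)x^k + \gamma_k u, \bar v^k \big) + \gamma_k \rho_k
\leq (1-\gamma_k) \varphi(x^k) + \gamma_k \Phi(u,\bar v^k) + c\gamma_k^2 .
\]
By concavity, $\gamma_k \Phi(u,\bar v^k) \leq \Phi(u,y^{k+1}) - (1-\gamma_k) \Phi(u,y^k)$. Adding the two inequalities and maximizing over $(u,v)$, we obtain
\[
\Gap(x^{k+1},y^{k+1}) \leq (1-\gamma_k) \Gap(x^k,y^k) + c \gamma_k^2 .
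\]
The statement follows from Lemma \ref{lem:rec}.
\end{proof}

Each step of Algorithm \ref{algo:im} is again a minimax problem over $X \times Y$, but it is an easier one in two respects. The gradient of $H_{\hat x,\gamma}$ with respect to $u$ is only $\gamma L_x$-Lipschitz continuous in $u$. Moreover, a response that is $\rho$-optimal for $H_{\hat x,\gamma}$ is $\gamma \rho$-optimal for $\Phi$. The next section shows why the second fact matters.

\section{An estimate for the correction term}

The following theorem is the core of the paper.

\begin{thm}\label{thm:corr}
Let $x \in \sR^n$ and $v^1,\dots,v^N \in Y$. Set $G^j := \nabla_x \Phi(x,v^j)$ for $1 \leq j \leq N$, and
\[
\Gamma := \varphi(x) - \frac{1}{N} \sum_{j=1}^N \Phi(x,v^j) \geq 0 .
\]
Then
\[
\bigg\lVert \Big( \sum_{j=2}^N (G^j - G^{j-1})^2 \Big)^{1/2} \bigg\rVert_1
\leq 6 L_{xy} \bigg\lVert \Big( \sum_{j=2}^N (v^j - v^{j-1})^2 \Big)^{1/2} \bigg\rVert_\infty + 24 N \sqrt{L_x \Gamma} .
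\]
\end{thm}

We prove it with the help of two lemmas. The first says that $\nabla_x \Phi(x,\cdot)$ is almost affine wherever $\Phi(x,\cdot)$ is almost affine.

\begin{lem}\label{lem:aff}
Let $v^1,\dots,v^N \in \sR^m$, let $\lambda_1,\dots,\lambda_N \geq 0$ have sum $1$, and set $v_\lambda := \sum_j \lambda_j v^j$.Then for every $x \in \sR^n$ it holds
\[
\Big\lVert \nabla_x \Phi(x,v_\lambda) - \sum_{j} \lambda_j \nabla_x \Phi(x,v^j) \Big\rVert_1^2
\leq 2 L_x \Big( \Phi(x,v_\lambda) - \sum_{j} \lambda_j \Phi(x,v^j) \Big).
\]
\end{lem}

\begin{proof}
The function $F := \Phi(\cdot,v_\lambda) - \sum_j \lambda_j \Phi(\cdot,v^j)$ is nonnegative on $\sR^n$, since $\Phi$ is concave in its second argument. We use the smoothness of $\Phi(\cdot,v_\lambda)$ and the convexity of the functions $\Phi(\cdot,v^j)$ to get
\[
0 \leq F(x+h) \leq F(x) + \inn{\nabla F(x)}{h} + \frac{L_x}{2} \norm{h}_\infty^2 \quad \forall h \in \sR^n .
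\]
The choice $h := -\tau \operatorname{sign}(\nabla F(x))$ gives $\norm{\nabla F(x)}_1 \leq F(x)/\tau + L_x \tau/2$ for every $\tau > 0$. The infimum of the right-hand side is $\sqrt{2 L_x F(x)}$.
\end{proof}

The second lemma transfers Grothendieck's inequality to Lipschitz maps.

\begin{lem}\label{lem:groth}
Let $G \colon \sR^m \to \sR^n$ satisfy $\norm{G(v) - G(v')}_1 \leq L \norm{v-v'}_\infty$ for all $v,v' \in \sR^m$. Let $v,h^1,\dots,h^q \in \sR^m$, and let $\xi,\xi'$ be independent and uniformly distributed on $[-\frac12,\frac12]^q$. Then
\[
\sE \Big\lVert G\Big( v + \sum_j \xi_j h^j \Big) - G\Big( v + \sum_j \xi'_j h^j \Big) \Big\rVert_1
\leq L \bigg\lVert \Big( \sum_j (h^j)^2 \Big)^{1/2} \bigg\rVert_\infty .
\]
\end{lem}

\begin{proof}
Mollification preserves the Lipschitz bound and approximates $G$ uniformly, so we may assume that $G$ is continuously differentiable. At every point, its Jacobian $J$ then satisfies $\norm{Jh}_1 \leq L \norm{h}_\infty$ for all $h$.

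Let $\Psi$ be the standard normal distribution function, and let $\zeta,\zeta'$ be independent standard Gaussian vectors in $\sR^q$. We can take $\xi_j = \Psi(\zeta_j) - \frac12$ and $\xi'_j = \Psi(\zeta'_j) - \frac12$. Set
\[
F(\zeta) := G\Big( v + \sum_j \big( \Psi(\zeta_j) - \tfrac12 \big) h^j \Big).
\]
For every $\theta$, the vector $\zeta_\theta := \zeta \sin\theta + \zeta' \cos\theta$ and its derivative $\dot\zeta_\theta = \zeta \cos\theta - \zeta' \sin\theta$ are independent standard Gaussian vectors. Therefore, for every component $F_i$,
\[
\sE \left| F_i(\zeta) - F_i(\zeta') \right| \leq \int_0^{\pi/2} \sE \big| \big\langle \nabla F_i(\zeta_\theta), \dot\zeta_\theta \big\rangle \big| \, d\theta
= \sqrt{\frac{\pi}{2}} \; \sE \norm{\nabla F_i(\zeta)}_2 .
\]
Let $J$ be the Jacobian of $G$ at the point corresponding to $\zeta$. Since $0 \leq \Psi' \leq 1/\sqrt{2\pi}$, Lemma \ref{lem:lin} yields
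\[
\sum_{i=1}^n \norm{\nabla F_i(\zeta)}_2 \leq \frac{1}{\sqrt{2\pi}} \bigg\lVert \Big( \sum_j (Jh^j)^2 \Big)^{1/2} \bigg\rVert_1
\leq \frac{2L}{\sqrt{2\pi}} \bigg\lVert \Big( \sum_j (h^j)^2 \Big)^{1/2} \bigg\rVert_\infty .
\]
Summing the previous estimate over $i$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
We may assume $N \geq 2$. Set
\[
G := \nabla_x \Phi(x,\cdot), \qquad \bar v := \frac1N \sum_{j=1}^N v^j, \qquad \bar G := \frac1N \sum_{j=1}^N G^j .
\]
For $\xi = (\xi_2,\dots,\xi_N) \in [-\frac12,\frac12]^{N-1}$ we put $\xi_1 := \xi_{N+1} := 0$ and define
\[
\lambda_j := \frac{1 + \xi_j - \xi_{j+1}}{N}, \qquad 1 \leq j \leq N.
\]
These weights lie in $[0,2/N]$ and have sum $1$. Summation by parts gives
\[
v(\xi) := \sum_{j=1}^N \lambda_j v^j = \bar v + \frac1N \sum_{j=2}^N \xi_j (v^j - v^{j-1}), \qquad
\sum_{j=1}^N \lambda_j G^j = \bar G + \frac1N \sum_{j=2}^N \xi_j (G^j - G^{j-1}).
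\]
Since $v(\xi) \in Y$ and every difference $\varphi(x) - \Phi(x,v^j)$ is nonnegative, we have
\[
\Phi(x,v(\xi)) - \sum_{j=1}^N \lambda_j \Phi(x,v^j) \leq \sum_{j=1}^N \lambda_j \big( \varphi(x) - \Phi(x,v^j) \big) \leq 2\Gamma .
\]
Thus, by Lemma \ref{lem:aff}, for every $\xi$ it holds
\[
\Big\lVert G(v(\xi)) - \bar G - \frac1N \sum_{j=2}^N \xi_j (G^j - G^{j-1}) \Big\rVert_1 \leq 2\sqrt{L_x \Gamma}.
\]
We apply this estimate to two independent, uniformly distributed vectors $\xi$ and $\xi'$. Then we use Lemma \ref{lem:groth} with $L := L_{xy}$ and $h^j := (v^j - v^{j-1})/N$. This gives
\begin{align*}
\sE \Big\lVert \sum_{j=2}^N (\xi_j - \xi'_j)(G^j - G^{j-1}) \Big\rVert_1
& \leq N \, \sE \norm{G(v(\xi)) - G(v(\xi'))}_1 + 4N\sqrt{L_x \Gamma} \\
& \leq L_{xy} \bigg\lVert \Big( \sum_{j=2}^N (v^j - v^{j-1})^2 \Big)^{1/2} \bigg\rVert_\infty + 4N\sqrt{L_x \Gamma}.
\end{align*}
By Lemma \ref{lem:khin}, applied to each coordinate, the left-hand side is at least
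$\frac16 \big\lVert \big( \sum_{j=2}^N (G^j - G^{j-1})^2 \big)^{1/2} \big\rVert_1$.
\end{proof}

\section{An explicit algorithm}

We now compute the approximate saddle points required by Algorithm \ref{algo:im}. The minimization variable makes optimistic steps, with weights $a^j$ that accumulate the correction terms. The maximization variable answers with inexact proximal steps. Its weights $d^j$ grow in those coordinates in which it moves.

\begin{mdframed}
\begin{algo}\label{algo:in}{\bf (Inner OGDA loop)}
Let $(\hat x,v^0) \in X \times Y$ and $0 < \gamma \leq 1$, and let $N,M \geq 1$ be integers. Set
\[
u^0 := \hat x, \quad g^0 := \nabla_x \Phi(\hat x,v^0), \quad a^0 := 0 \in \sR^n, \quad d^1 := \frac{L_{xy}}{m}(1,\dots,1) \in \sR^m .
\]
For $j = 1,\dots,N$ perform the following steps.
\begin{enumerate}
\item Choose
\[
u^j \in \argmin_{u \in X} \left\{ \Big\langle \sum_{p=1}^{j-1} g^p + g^{j-1}, u \Big\rangle + \frac12 \sum_{p=1}^{j-1} \norm{u - u^p}^2_{a^p - a^{p-1}} \right\}
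\]
and set $\hat x^j := (1-\gamma)\hat x + \gamma u^j$.
\item Starting from $w^0 := v^{j-1}$, compute for $r = 0,\dots,M-1$
\begin{align*}
s^r & := \argmax_{v \in Y} \left\{ \frac1\gamma \inn{\nabla_y \Phi(\hat x^j,w^r)}{v} - \frac12 \norm{v - v^{j-1}}^2_{d^j} \right\}, \\
w^{r+1} & := (1-\gamma_r) w^r + \gamma_r s^r,
\end{align*}
where $\gamma_r = \frac{2}{r+2}$, and set $v^j := w^M$.
\item Set $g^j := \nabla_x \Phi(\hat x^j,v^j)$ and
\[
a^j := \big( (a^{j-1})^2 + (g^j - g^{j-1})^2 \big)^{1/2}, \qquad d^{j+1} := d^j + \frac18 d^j (v^j - v^{j-1})^2 .
\]
\end{enumerate}
Return $\bar u := \frac1N \sum_{j=1}^N u^j$ and $\bar v := \frac1N \sum_{j=1}^N v^j$.
\end{algo}
\end{mdframed}

From one step to the next, the vector in the inner product in (i) increases by $g^j + (g^j - g^{j-1})$, which is the OGDA direction. The loop evaluates $\nabla_x \Phi$ exactly $N+1$ times and $\nabla_y \Phi$ exactly $NM$ times, always at points of $X \times Y$. When $X$ and $Y$ are cubes, the subproblems separate over the coordinates and each of them costs $\bO(n+m)$ arithmetic operations.

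In the next three statements we refer to one run of Algorithm \ref{algo:in} and write
\[
H := H_{\hat x,\gamma}, \qquad \delta := \frac{8L_y}{\gamma(M+1)}, \qquad
\sigma := \frac{\norm{d^{N+1}}_1}{L_{xy}} \geq 1, \qquad
Q := \bigg\lVert \Big( \sum_{j=1}^N (v^j - v^{j-1})^2 \Big)^{1/2} \bigg\rVert_\infty .
\]
The two lemmas below bound the errors of the two variables separately. Their proofs are given in the Appendix.

\begin{lem}\label{lem:u}
For every $u \in X$ it holds
\[
\sum_{j=1}^N \big( H(u^j,v^j) - H(u,v^j) \big) \leq 3 \norm{a^N}_1 .
\]
\end{lem}

\begin{lem}\label{lem:v}
The following statements are true:
\begin{enumerate}
\item for every $v \in Y$ it holds
\[
\sum_{j=1}^N \big( H(u^j,v) - H(u^j,v^j) \big) \leq L_{xy}(4 - 2\sigma) + N\delta ;
\]
\item $Q^2 \leq \min\{ 4N, \ 12 \log(m\sigma) \}$.
\end{enumerate}
\end{lem}

Theorem \ref{thm:corr} links these two estimates.

\begin{thm}\label{thm:in}
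The pair $(\bar u,\bar v)$ returned by Algorithm \ref{algo:in} is a $\rho$-saddle point of $H$ with
\[
\rho \leq 5208 \, \gamma L_x + \frac{16 L_y}{\gamma(M+1)} + 1020 \, L_{xy} \min\left\{ \frac{\omega}{N}, \frac{1}{\sqrt N} \right\}.
\]
\end{thm}

\begin{proof}
We set
\[
\rho := \max_{(u,v) \in X \times Y} \frac1N \sum_{j=1}^N \big( H(u^j,v) - H(u,v^j) \big).
\]
Since $H$ is convex-concave, $(\bar u,\bar v)$ is a $\rho$-saddle point of $H$. Adding the inequalities of Lemma \ref{lem:u} and Lemma \ref{lem:v}(i) gives
\begin{equation}\label{sumreg}
N\rho \leq 3\norm{a^N}_1 + L_{xy}(4 - 2\sigma) + N\delta .
\end{equation}

We will apply Theorem \ref{thm:corr} at the point $\bar x := (1-\gamma)\hat x + \gamma \bar u$. For every $v \in Y$ we have
\[
\Phi(\bar x,v) = \gamma H(\bar u,v) \leq \frac{\gamma}{N} \sum_{j=1}^N H(u^j,v).
\]
Taking $u := \bar u$ in the definition of $\rho$, we deduce that
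\begin{equation}\label{Gamma}
0 \leq \Gamma := \varphi(\bar x) - \frac1N \sum_{j=1}^N \Phi(\bar x,v^j) \leq \gamma \rho .
\end{equation}
Let $G^j := \nabla_x \Phi(\bar x,v^j)$ for $0 \leq j \leq N$. By \eqref{lip},
\[
\norm{G^1 - G^0}_1 \leq 2L_{xy} \qquad \text{and} \qquad
\norm{g^j - G^j}_1 \leq \gamma L_x \norm{u^j - \bar u}_\infty \leq 2\gamma L_x \quad \text{for } 0 \leq j \leq N.
\]
Recall that $a^N = \big( \sum_{j=1}^N (g^j - g^{j-1})^2 \big)^{1/2}$. We use in each coordinate the triangle inequality for the Euclidean norm and the bound $\norm{\cdot}_2 \leq \norm{\cdot}_1$, and then Theorem \ref{thm:corr} together with \eqref{Gamma}. This gives
\begin{align*}
\norm{a^N}_1 & \leq 4\gamma L_x N + 2L_{xy} + \bigg\lVert \Big( \sum_{j=2}^N (G^j - G^{j-1})^2 \Big)^{1/2} \bigg\rVert_1 \\
& \leq 4\gamma L_x N + 2L_{xy} + 6L_{xy} Q + 24N\sqrt{\gamma L_x \rho}.
\end{align*}
Inserting this into \eqref{sumreg} and dividing by $N$, we get
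\[
\rho \leq \delta + 12\gamma L_x + 72\sqrt{\gamma L_x \rho} + \frac{L_{xy}}{N} (10 + 18Q - 2\sigma).
\]
Since $72\sqrt{\gamma L_x \rho} \leq \frac12 \rho + 2592 \gamma L_x$, it follows that
\begin{equation}\label{almost}
\rho \leq 2\delta + 5208\gamma L_x + \frac{2L_{xy}}{N} (10 + 18Q - 2\sigma).
\end{equation}

It remains to use the two bounds of Lemma \ref{lem:v}(ii). The first gives $10 + 18Q - 2\sigma \leq 46\sqrt N$. The second gives $18Q \leq 63\sqrt{\log m} + 63\sqrt{\sigma}$. As $63\sqrt\sigma - 2\sigma \leq 63^2/8 < 500$, we also have
\[
10 + 18Q - 2\sigma \leq 510 + 63\sqrt{\log m} \leq 510\,\omega .
\]
Together with \eqref{almost}, these two estimates prove the statement.
\end{proof}

We can now state the complete method.

\begin{mdframed}
\begin{algo}\label{algo:ex}{\bf (Explicit Fast OGDA on the cube)}
Let $(x^0,y^0) \in X \times Y$, and let $\Lambda > 0$ satisfy $\Lambda \geq L_x$. For every $k \geq 0$ set
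\[
\gamma_k := \frac{2}{k+2}, \qquad \kappa_k := \frac{L_{xy}}{\Lambda \gamma_k}, \qquad
N_k := \left\lceil \min\{ \omega \kappa_k, \kappa_k^2 \} \right\rceil, \qquad
M_k := 1 + \left\lfloor \frac{L_y}{\Lambda \gamma_k^2} \right\rfloor .
\]
Let $(\bar u^k,\bar v^k)$ be the output of Algorithm \ref{algo:in} for $(\hat x,v^0,\gamma,N,M) := (x^k,y^k,\gamma_k,N_k,M_k)$, and set
\[
x^{k+1} := (1-\gamma_k) x^k + \gamma_k \bar u^k, \qquad y^{k+1} := (1-\gamma_k) y^k + \gamma_k \bar v^k .
\]
\end{algo}
\end{mdframed}

\begin{thm}\label{thm:main}
Let $(x^k,y^k)_{k \geq 0}$ be generated by Algorithm \ref{algo:ex}, and let $\varepsilon > 0$. The following statements are true, with absolute implied constants:
\begin{enumerate}
\item for every $k \geq 1$ it holds
\[
\Gap(x^k,y^k) \leq \frac{25000 \, \Lambda}{k+1};
\]
\item for $\Lambda := \max\{L_x,\varepsilon\}$, an iterate with duality gap at most $\varepsilon$ is reached after
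\[
\bO\left( \left( 1 + \frac{L_x}{\varepsilon} \right)
\left( 1 + \min\left\{ \frac{\omega L_{xy}}{\varepsilon}, \frac{L_{xy}^2}{\varepsilon^2} \right\} \right)
\left( 1 + \frac{L_y}{\varepsilon}\left( 1 + \frac{L_x}{\varepsilon} \right) \right) \right)
\]
evaluations of partial gradients of $\Phi$;
\item if $L_x, L_{xy}, L_y \leq L$ and $\varepsilon \leq L$, then the number of evaluations in {\rm (ii)} is
\[
\bO\left( \left( \frac{L}{\varepsilon} \right)^4 \min\left\{ \omega, \frac{L}{\varepsilon} \right\} \right).
\]
In particular, it is $\bO((L/\varepsilon)^5)$ for all $n$ and $m$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) By the choice of $N_k$ and $M_k$,
\[
L_{xy} \min\left\{ \frac{\omega}{N_k}, \frac{1}{\sqrt{N_k}} \right\} \leq \frac{L_{xy}}{\kappa_k} = \Lambda \gamma_k
\qquad \text{and} \qquad
\frac{L_y}{\gamma_k(M_k+1)} \leq \Lambda \gamma_k .
\]
Theorem \ref{thm:in} shows that Algorithm \ref{algo:ex} is an instance of Algorithm \ref{algo:im} with
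\[
\rho_k \leq (5208 + 16 + 1020)\Lambda \gamma_k = 6244 \, \Lambda \gamma_k .
\]
The statement follows from Theorem \ref{thm:im}.

(ii) By (i), it suffices to perform $K := \lceil 25000\Lambda/\varepsilon \rceil = \bO(1 + L_x/\varepsilon)$ outer iterations. For every $k < K$ we have $1/\gamma_k = \bO(\Lambda/\varepsilon)$, and hence
\[
\kappa_k = \bO\left( \frac{L_{xy}}{\varepsilon} \right) \qquad \text{and} \qquad M_k = \bO\left( 1 + \frac{L_y \Lambda}{\varepsilon^2} \right).
\]
Iteration $k$ uses $N_k + 1 + N_k M_k \leq 3N_k M_k$ evaluations. Summing over $k<K$ gives the bound.

(iii) This is a special case of (ii).
\end{proof}

For a bilinear problem we have $L_x = L_y = 0$, and we can take $L_{xy} = \norm{A}_{\infty \to 1}$ whenever $A \neq 0$. Statement (ii) then gives the bound announced in the introduction.

\begin{rmk}{\bf (the roles of the momentum and of the correction term)}
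The momentum supplies the factor $\gamma$ in \eqref{Gamma}. Without it, the error term of Theorem \ref{thm:corr} would contribute $\sqrt{L_x \rho}$ instead of $\sqrt{\gamma L_x \rho}$, and the argument would only give $\rho = \bO(L_x)$. The correction term makes the error in Lemma \ref{lem:u} depend on the increments of the gradients rather than on the gradients themselves. Together with the weights $d^j$, this reduces the length of the inner loop from the order $k^2$ to the order $\omega k$.
\end{rmk}

\begin{rmk}{\bf (what remains open)}
We do not determine the optimal exponent of $L/\varepsilon$. Up to logarithmic factors it lies between $1$, by \eqref{GNbound}, and $4$, by Theorem \ref{thm:main}. The numerical constants have not been optimized, and we make no claim about practical performance. As in the smoothness class of \cite{GN}, the function is assumed to be defined on the whole space. This is used in Lemmas \ref{lem:aff} and \ref{lem:groth}, although the algorithm only evaluates gradients on $X \times Y$. Finally, the analysis uses the function $\Phi$ itself, and not only the monotonicity of $V$. We make no claim for general monotone operators.
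\end{rmk}

\appendix
\counterwithin{thm}{section}

\section{Appendix}

We first state three auxiliary facts and then prove the two lemmas on the inner loop.

\subsection{Auxiliary results}

\begin{lem}\label{lem:rec}
Let $c \geq 0$ and $K \geq 1$. If real numbers $e_0,\dots,e_K$ satisfy $e_{k+1} \leq (1-\gamma_k) e_k + c\gamma_k^2$ for $0 \leq k < K$, then $e_K \leq \frac{4c}{K+1}$.
\end{lem}

\begin{proof}
Set $\E_k := k(k+1)e_k$. Multiplying the assumption by $(k+1)(k+2)$ gives $\E_{k+1} \leq \E_k + 4c$. Since $\E_0 = 0$, we obtain $\E_K \leq 4cK$.
\end{proof}

We use Grothendieck's inequality \cite{Grothendieck} with the constant of Krivine \cite{Krivine}, in the following form. Let $J \in \sR^{n \times m}$ satisfy $\norm{Jh}_1 \leq L\norm{h}_\infty$ for all $h \in \sR^m$. Then, for all vectors $p_1,\dots,p_n,b_1,\dots,b_m$ in the unit ball of a Euclidean space,
\begin{equation}\label{GI}
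\sum_{i,l} J_{il} \inn{p_i}{b_l} \leq \frac{\pi}{2\log(1+\sqrt2)} \, L \leq 2L .
\end{equation}
The next lemma is a well-known reformulation.

\begin{lem}\label{lem:lin}
For $J$ as above and all $h^1,\dots,h^q \in \sR^m$ it holds
\[
\bigg\lVert \Big( \sum_j (Jh^j)^2 \Big)^{1/2} \bigg\rVert_1 \leq 2L \bigg\lVert \Big( \sum_j (h^j)^2 \Big)^{1/2} \bigg\rVert_\infty .
\]
\end{lem}

\begin{proof}
Set $b_l := (h^1_l,\dots,h^q_l) \in \sR^q$. The right-hand side is $2L \max_l \norm{b_l}_2$. The left-hand side is $\sum_i \norm{\sum_l J_{il} b_l}_2$, which equals $\sum_{i,l} J_{il} \inn{p_i}{b_l}$ for suitable unit vectors $p_i$. By homogeneity, the statement follows from \eqref{GI}.
\end{proof}

The last fact is a version of Khintchine's inequality.

\begin{lem}\label{lem:khin}
Let $\xi,\xi'$ be independent and uniformly distributed on $[-\frac12,\frac12]^q$. Then for every $b \in \sR^q$ it holds
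$\sE \big| \sum_j b_j (\xi_j - \xi'_j) \big| \geq \frac16 \norm{b}_2$.
\end{lem}

\begin{proof}
The variables $\xi_j - \xi'_j$ are independent and symmetric, and $\sE|\xi_j - \xi'_j| = \frac13$. Let $\epsilon_j$ be their signs and set $Z := \sum_j b_j \epsilon_j$. Conditioning on the signs and using Jensen's inequality, we see that the expectation in the statement is at least $\frac13 \sE|Z|$. We have $\sE Z^2 = \norm{b}_2^2$ and $\sE Z^4 \leq 3\norm{b}_2^4$. H\"older's inequality $\sE Z^2 \leq (\sE|Z|)^{2/3} (\sE Z^4)^{1/3}$ then gives $\sE|Z| \geq \norm{b}_2/\sqrt3$, and $3\sqrt3 < 6$.
\end{proof}

\subsection{Proofs of the lemmas on the inner loop}

\begin{proof}[Proof of Lemma \ref{lem:u}]
For $1 \leq j \leq N$ we set $e^j := g^j - g^{j-1}$ and
\[
P_j(u) := \sum_{p=1}^j \Big( \inn{g^p}{u} + \frac12 \norm{u - u^p}^2_{a^p - a^{p-1}} \Big), \qquad P_0 := 0 .
\]
We have
\[
P_j(u) - \inn{e^j}{u} = \Big( P_{j-1}(u) + \inn{g^{j-1}}{u} \Big) + \frac12 \norm{u - u^j}^2_{a^j - a^{j-1}} .
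\]
The point $u^j$ minimizes over $X$ both summands on the right-hand side. The function on the left-hand side is a convex quadratic with Hessian $\operatorname{diag}(a^j)$. Hence, for every $u \in X$,
\[
P_j(u) \geq P_j(u^j) + \inn{e^j}{u - u^j} + \frac12 \norm{u - u^j}^2_{a^j}
\geq P_j(u^j) - \frac12 \sum_{i \colon a^j_i > 0} \frac{(e^j_i)^2}{a^j_i},
\]
where we used that $a^j_i = 0$ implies $e^j_i = 0$. Furthermore,
\[
(e^j_i)^2 = (a^j_i)^2 - (a^{j-1}_i)^2 \leq 2a^j_i (a^j_i - a^{j-1}_i)
\qquad \text{and} \qquad
P_j(u^j) = P_{j-1}(u^j) + \inn{g^j}{u^j}.
\]
It follows that
\[
\min_X P_j \geq \min_X P_{j-1} + \inn{g^j}{u^j} - \big( \norm{a^j}_1 - \norm{a^{j-1}}_1 \big).
\]
We sum over $j$ and use that $X$ has $\ell_\infty$ diameter at most $2$. For every $u \in X$ this gives
\[
\sum_{j=1}^N \inn{g^j}{u^j} \leq P_N(u) + \norm{a^N}_1 \leq \sum_{j=1}^N \inn{g^j}{u} + 3\norm{a^N}_1 .
\]
Since $g^j = \nabla_u H(u^j,v^j)$, the statement follows from the convexity of $H(\cdot,v^j)$.
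\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:v}]
(i) Fix $j$ and $v \in Y$. We write $d := d^j$ and
\[
h := H(u^j,\cdot), \qquad q := \frac12 \norm{\cdot - v^{j-1}}_d^2, \qquad F := h - q .
\]
The function $h$ is concave, and its gradient is $\beta$-Lipschitz continuous from $\ell_\infty$ to $\ell_1$, with $\beta := L_y/\gamma$. Since $q$ is convex and $\norm{s^r - w^r}_\infty \leq 2$, for $0 \leq r < M$ we have
\[
F(w^{r+1}) \geq (1-\gamma_r) F(w^r) + \gamma_r \Big( h(w^r) + \inn{\nabla h(w^r)}{s^r - w^r} - q(s^r) \Big) - 2\beta\gamma_r^2 .
\]
The point $s^r$ maximizes over $Y$ the function $\inn{\nabla h(w^r)}{\cdot} - q$, whose Hessian is $-\operatorname{diag}(d)$. Therefore the expression in the large parentheses is at least
\[
h(w^r) + \inn{\nabla h(w^r)}{v - w^r} - q(v) + \frac12 \norm{v - s^r}_d^2 \geq F(v) + \frac12 \norm{v - s^r}_d^2 .
\]
By convexity, $\norm{v - w^{r+1}}_d^2 \leq (1-\gamma_r)\norm{v - w^r}_d^2 + \gamma_r \norm{v - s^r}_d^2$. Consequently, the numbers
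\[
e_r := F(v) - F(w^r) + \frac12 \norm{v - w^r}_d^2
\]
satisfy $e_{r+1} \leq (1-\gamma_r) e_r + 2\beta\gamma_r^2$. Lemma \ref{lem:rec} gives $e_M \leq \delta$, which means that
\begin{equation}\label{three}
H(u^j,v) - H(u^j,v^j) \leq \frac12 \norm{v - v^{j-1}}^2_{d^j} - \frac12 \norm{v - v^j}^2_{d^j} - \frac12 \norm{v^j - v^{j-1}}^2_{d^j} + \delta .
\end{equation}

We sum \eqref{three} over $j$. The weights $d^j$ are componentwise nondecreasing, so the first two terms on the right-hand side add up to at most
\[
\frac12 \norm{v - v^0}^2_{d^1} + \frac12 \sum_{j=2}^N \norm{v - v^{j-1}}^2_{d^j - d^{j-1}} \leq 2\norm{d^N}_1 \leq 2\sigma L_{xy} .
\]
By the update rule for the weights,
\[
\frac12 \sum_{j=1}^N \norm{v^j - v^{j-1}}^2_{d^j} = 4\big( \norm{d^{N+1}}_1 - \norm{d^1}_1 \big) = 4(\sigma - 1)L_{xy} .
\]
This proves (i).

(ii) The bound $Q^2 \leq 4N$ follows from $\norm{v^j - v^{j-1}}_\infty \leq 2$. For $0 \leq \tau \leq 4$ we have
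\[
\log\left( 1 + \frac{\tau}{8} \right) \geq \frac{\tau}{8 + \tau} \geq \frac{\tau}{12}.
\]
Hence, for every coordinate $l$,
\[
\sum_{j=1}^N (v^j_l - v^{j-1}_l)^2 \leq 12 \log \frac{d^{N+1}_l}{d^1_l} \leq 12 \log(m\sigma). \qedhere
\]
\end{proof}

\end{document}
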